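\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}

\title[Density of anisotropic stationary varifolds]{Upper density bounds for stationary varifolds characterize the area integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

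\begin{document}

\begin{abstract}
We prove that the codimension-one stationary varifolds of a smooth elliptic integrand obey upper density bounds if and only if the integrand is a linear image of the area. Every other integrand, in every dimension $m\geq2$, has a stationary rectifiable varifold of finite mass and multiplicity at least one whose density is infinite at a point. In $\R^3$ we characterize the optimal exponent of mass decay for each integrand. For a dense set of integrands the examples are integral. Integral examples exist for integrands arbitrarily close to the area in every dimension $m\geq 2$ and every codimension.
\end{abstract}

\maketitle

\section{Introduction}

We prove that upper density bounds for stationary varifolds of codimension one fail for every smooth elliptic integrand other than the linear images of the area. For the area, the monotonicity formula~\cite{All72} shows that a stationary $m$-varifold in $B_1$ satisfies
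\begin{equation}\label{eq:upper}
\|V\|(B_r)\leq C\,r^m\,\|V\|(B_1),\qquad 0<r<1,
\end{equation}
with $C=1$. This estimate makes densities finite and blow-up sequences compact.

Allard~\cite{All74} showed that a monotonicity identity of the classical type forces the integrand to be the area, up to a linear change of variables. His theorem does not decide whether the \emph{consequences} of monotonicity survive, and several of them now turn out to do so. Lower density bounds follow from the anisotropic Michael--Simon inequality. Building on ideas of Almgren, De Philippis and Pigati~\cite{DP} proved this inequality for surfaces in $\R^3$ and integrands near the area. Firester and Tsiamis~\cite{FT} then obtained it for all convex integrands in codimension one, and De Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR} under the condition (AC1). With this tool, De Rosa, Firester, and Tsiamis~\cite{DFT} established Allard's $\ve$-regularity theorem in all codimensions under the quadratic exposed condition (QEC), extending~\cite{All86,DT}.

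The upper bound~\eqref{eq:upper} has remained open, and the Michael--Simon inequality does not provide it; see~\cite[\S1.1]{DP} and~\cite{DR}. Local area bounds are a hypothesis in Allard's estimates for stable hypersurfaces~\cite{All83}. De Philippis, De Rosa, and Li~\cite{DDL} identify their absence as the main obstacle in the theory of anisotropic critical points, and recover them for min-max solutions by constructing special sweepouts.

We call a norm $F$ on $\R^{m+1}$ \emph{elliptic} if it is smooth away from the origin and $D^2F(\nu)$ is positive definite on $\nu^\perp$ for $\nu\neq0$. We call it \emph{ellipsoidal} if $F^2$ is a quadratic form. The energy of a hypersurface with unit normal $\nu$ is $\int F(\nu)\,d\mathcal H^m$. Our first result settles the problem for all these energies.

\begin{theorem}\label{thm:main}
Let $m\geq2$ and let $F$ be an elliptic norm on $\R^{m+1}$. The following are equivalent.
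\begin{enumerate}[(i)]
\item $F$ is ellipsoidal.
\item There is a constant $C$ such that~\eqref{eq:upper} holds for all $F$-stationary $m$-varifolds in $B_1$.
\item Every $F$-stationary rectifiable $m$-varifold in $B_1$ with finite mass and multiplicity at least one has finite lower density at every point.
\end{enumerate}
If $F$ is not ellipsoidal, there are an $F$-stationary rectifiable $m$-varifold $V$ in $B_1$ with finite mass and multiplicity at least one, an $(m-2)$-dimensional subspace $Z$, and $c,\delta>0$ such that
\begin{equation}\label{eq:blowup}
\|V\|(B_r(x))\geq c\,r^{m-\delta}\qquad\text{whenever }x\in Z\text{ and }B_r(x)\subset B_1 .
\end{equation}
\end{theorem}

Our second result gives the correct replacement for~\eqref{eq:upper} in $\R^3$. A vector field is \emph{expanding} if, to first order, it decreases the $F$-energy of no plane element (Definition~\ref{def:expanding}). Let $\alpha_F$ be the supremum of the $\alpha\in(1,2]$ for which $\R^3\setminus\{0\}$ carries a non-zero expanding field that is homogeneous of degree $1-\alpha$.

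\begin{theorem}\label{thm:exponent}
Let $F$ be an elliptic norm on $\R^3$. Then $1<\alpha_F\leq2$, and $\alpha_F=2$ if and only if $F$ is ellipsoidal. Moreover:
\begin{enumerate}[(i)]
\item Every $F$-stationary $2$-varifold in $B_1$ satisfies
\[
\|V\|(B_r)\leq C_F\,r^{\alpha_F}\log(2/r)\,\|V\|(B_1),\qquad 0<r<1 .
\]
\item For every $\beta\in(\alpha_F,2]$ there is an $F$-stationary $2$-varifold $V$ in $\R^3$ with
\[
C^{-1}r^\beta\leq\|V\|(B_r)\leq Cr^\beta\qquad\text{for all }r>0 .
\]
Away from the origin, $V$ is a locally finite sum of flat triangles with constant weights. Its multiplicity is at least one in $B_1$.
\end{enumerate}
\end{theorem}

The multiplicities in these theorems are real numbers. For a dense set of integrands they can be taken to be integers.

\begin{theorem}\label{thm:integral}
Let $2\leq m<N$.
\begin{enumerate}[(i)]
\item For a $C^\infty$-dense set of elliptic norms $F$ on $\R^{m+1}$, there is an $F$-stationary integral $m$-varifold of finite mass in $B_1$ that satisfies~\eqref{eq:blowup}.
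\item Every $C^\infty$ neighborhood of the area integrand on the Grassmannian $\G(N,m)$ contains an integrand $\Psi$ with a $\Psi$-stationary integral $m$-varifold of finite mass in $B_1\subset\R^N$ that satisfies~\eqref{eq:blowup}.
\end{enumerate}
\end{theorem}

Integrands that are $C^2$-close to the area satisfy the uniform scalar atomic condition (USAC)~\cite{DT}, and hence QEC. So neither condition implies that stationary integral varifolds have finite density, although both give $\ve$-regularity. We do not prove that integer multiplicities can be achieved for \emph{every} non-ellipsoidal norm, and we make no claim about smooth or stable hypersurfaces.

\subsection{Ideas and strategy of the proofs}

Everything reduces to $\R^3$. There we look for finitely many triangles with positive weights whose rescaled copies are in equilibrium, where shrinking by a factor $q$ multiplies the weights by $\lambda=q^{2-\beta}$. This is a linear programming problem. If it has no solution, duality yields an \emph{edge field}: a virtual displacement of each rational segment that decreases the energy of no triangle. This is an analogue for surfaces of the duality between stresses and expansive motions of frameworks~\cite{RW,CDR}.

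The difficulty is that different segments through one point may be displaced in unrelated ways. For the area, such edge fields do exist, and stationary polyhedral varifolds are very special: White~\cite{Wh} showed that they minimize mass as chains with coefficients in $\bigwedge^m\R^N$. Our main observation, Proposition~\ref{prop:average}, is that for every non-ellipsoidal norm an edge field as above can be averaged to a non-zero expanding vector field. The proof rests on two functional equations. The first is rigid by Blaschke's theorem on shadow boundaries and gives local bounds for edge fields. The second is rigid by the Maschke--Pick--Berwald theorem and forces the segments through a point to move together.

It remains to show that $\alpha_F<2$. The first functional equation shows that an expanding field of degree $-1$ is radial. Radial fields are then excluded by an argument in the spirit of~\cite{All74}, and compactness excludes the nearby degrees. Finally, testing the first variation with a mollification of the extremal field proves Theorem~\ref{thm:exponent}$(i)$.

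\section{Preliminaries}\label{sec:prelim}

Let $F$ be an elliptic norm and write $\xi:=DF$. We identify a hyperplane with its unit normals $\pm\nu$. The first variation of a codimension-one varifold is (see~\cite{DDG})
\begin{equation}\label{eq:fv}
[\delta_FV](X)=\int\la B(\nu),DX(x)\rg\,dV(x,\nu),\qquad \la B(\nu),A\rg:=F(\nu)\tr A-\nu\cdot A\,\xi(\nu),
\end{equation}
and $V$ is $F$-stationary if this vanishes for all $X\in C^1_c$. Until the proof of Theorem~\ref{thm:main} we work in $\R^3$, and we set $\Omega:=\R^3\setminus\{0\}$. We fix a smooth mollifier $\eta$ that is positive in $B_1$ and zero elsewhere, and put $\eta_r:=r^{-3}\eta(\cdot/r)$.

The map $\xi$ is odd and $0$-homogeneous. It sends $\Sp^2$ diffeomorphically onto the boundary of the Wulff shape $W$, the unit ball of the dual norm $F^\circ$. The surface $\partial W$ has positive curvature, and its tangent plane at $\xi(\nu)$ is $\nu^\perp$. By strict convexity,
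\begin{equation}\label{eq:convex}
g\cdot\xi(\nu)\leq F(g),\qquad\text{with equality if and only if }g\in[0,\infty)\,\nu .
\end{equation}
We record two consequences.
\begin{enumerate}[(a)]
\item If $u,v_1,v_2$ are linearly independent, then so are $u,\xi(u\times v_1),\xi(u\times v_2)$. Indeed, the vectors $\nu_i=u\times v_i$ span $u^\perp$, and the matrix $(\nu_i\cdot\xi(\nu_j))$ has positive determinant by~\eqref{eq:convex}.
\item There is $c_0\in(0,1)$ such that, if $|e|=1$ and $|y-e|\leq c_0$, then $y$ is a positive multiple of $\xi(\nu)$ for a unit vector $\nu$ with $\nu\cdot e\geq c_0$. This holds because $\nu\cdot\xi(\nu)/|\xi(\nu)|$ has a positive minimum on $\Sp^2$.
\end{enumerate}

We use two classical characterizations of ellipsoids. Suppose that $F$ is not ellipsoidal, so that $W$ is not an ellipsoid.

\smallskip\noindent\emph{Blaschke's theorem}~\cite{Bl} states that a smooth strictly convex body in $\R^3$ is an ellipsoid if all its shadow boundaries under parallel illumination are planar. The shadow boundary of $W$ in the direction $x$ is $\Gamma_x:=\{\xi(\nu):0\neq\nu\perp x\}$. Hence the open cone
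\[
\mathcal O:=\{x\in\Omega:\Gamma_x\text{ spans }\R^3\}
\]
is non-empty.

\smallskip\noindent\emph{The Maschke--Pick--Berwald theorem}~\cite[Chapter II]{NS} states that a connected non-degenerate hypersurface with vanishing affine cubic form lies in a quadric. Near any of its points, and in suitable linear coordinates, $\partial W$ is a graph
\begin{equation}\label{eq:graph}
\{(y,1-h(y))\},\qquad h(y)=\tfrac12|y|^2+P(y)+O(|y|^4),\quad y\in\R^2,
\end{equation}
with $P$ a homogeneous cubic. The affine cubic form at this point is a non-zero multiple of the trace-free part of $P$. Hence there is a non-empty open set $\mathcal N\subset\Sp^2$ such that, at the points $\xi(\nu)$ with $\nu\in\mathcal N$, the restriction of $P$ to the unit circle is a trigonometric polynomial of degree exactly three.

\subsection{Two functional equations}

In this subsection $F$ is not ellipsoidal.

\begin{lemma}\label{lem:first}
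Let $g:\Sp^2\to\R^3$ satisfy
\begin{equation}\label{eq:first}
g(\tau)\perp\tau,\qquad (g(\tau)-g(\sigma))\cdot\xi(\tau\times\sigma)=0\quad\text{for }\tau\neq\pm\sigma .
\end{equation}
Then $g=0$. If $g$ is measurable and~\eqref{eq:first} holds for almost every $(\tau,\sigma)$, then $g=0$ almost everywhere.
\end{lemma}

\begin{proof}
If $\tau,\sigma_1,\sigma_2$ are independent, then by (a) the equations determine $g(\tau)$ from $g(\sigma_1)$ and $g(\sigma_2)$, continuously in $\tau$. So $g$ is continuous. In the measurable case, Fubini's theorem gives a basis $\sigma_1,\sigma_2,\sigma_3$ such that~\eqref{eq:first} holds for $\sigma=\sigma_i$ and almost every $\tau$. The same argument then gives a continuous representative, which satisfies~\eqref{eq:first} everywhere.

For $\nu\in\Sp^2$, the number $\gamma(\nu):=g(\tau)\cdot\xi(\nu)$ does not depend on the unit vector $\tau\perp\nu$. The function $\gamma$ is continuous and odd. If it vanishes identically, then $g=0$ by (a). Otherwise it has a positive maximum at some $\nu_0$. For $\tau\perp\nu_0$ we then have $g(\tau)\neq0$ and, since $g(\tau)\perp\tau$,
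\[
\gamma(\nu_0)=g(\tau)\cdot\xi(\nu_0)\leq F(g(\tau))=\gamma\bigl(g(\tau)/|g(\tau)|\bigr)\leq\gamma(\nu_0).
\]
By~\eqref{eq:convex}, $g(\tau)=c:=\gamma(\nu_0)\nu_0/F(\nu_0)$ for all $\tau\perp\nu_0$. Every great circle meets $\nu_0^\perp$, so $\gamma(\nu)=c\cdot\xi(\nu)$ for all $\nu$. Thus $g(\tau)-c$ is orthogonal to $\Gamma_\tau$ for every $\tau$. For $\tau\in\mathcal O$ this gives $c=g(\tau)\perp\tau$. This is impossible, because $\mathcal O$ is open and $c\neq0$.
\end{proof}

We need a finite version that is stable under perturbation and uses only inequalities.

\begin{lemma}\label{lem:frame}
Let $\tau_1\in\Sp^2$. There are a finite set $\mathcal D=-\mathcal D=\{\tau_1,\dots,\tau_n\}\subset\Sp^2$ containing $e_1,e_2,e_3$, and constants $\ve,C>0$, with the following property. If $|v_i-\tau_i|\leq\ve$, $g_i\perp v_i$, $t\geq0$, and
\[
(g_i-g_j)\cdot\xi(v_i\times v_j)\geq-t\qquad\text{whenever }\tau_i\neq\pm\tau_j,
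\]
then $\max_i|g_i|\leq Ct$.
\end{lemma}

\begin{proof}
Consider finite symmetric sets $\mathcal D$ containing $\tau_1,e_1,e_2,e_3$. By (a), a solution of~\eqref{eq:first} on $\mathcal D$ is determined by $(g(e_1),g(e_2),g(e_3))$. These triples form a subspace $L_{\mathcal D}\subset\R^9$ that decreases as $\mathcal D$ grows. A triple lying in every $L_{\mathcal D}$ defines a solution on $\Sp^2$, and so vanishes by Lemma~\ref{lem:first}. We can therefore fix $\mathcal D$ with $L_{\mathcal D}=\{0\}$.

Suppose that no $\ve,C$ work for this set. Normalizing and passing to a limit, we find a non-zero $g$ on $\mathcal D$ with $g(\tau)\perp\tau$ and $(g(\tau)-g(\sigma))\cdot\xi(\tau\times\sigma)\geq0$. The four pairs $(\tau,\sigma)$, $(\sigma,-\tau)$, $(-\tau,-\sigma)$, $(-\sigma,\tau)$ have the same cross product, so their left-hand sides sum to zero. Hence each is zero, and $g$ solves~\eqref{eq:first} on $\mathcal D$. This is a contradiction.
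\end{proof}

\begin{lemma}\label{lem:second}
Let $g:\Q^3\setminus\{0\}\to\R^3$ satisfy $g(v)\perp v$, $g(sv)=sg(v)$ for $s\in\Q\setminus\{0\}$, and
\begin{equation}\label{eq:second}
\xi(u\times v)\cdot\bigl(g(u)+g(v)-g(u+v)\bigr)=0\qquad\text{whenever }u\times v\neq0 .
\end{equation}
Then $g(v)=c\times v$ for a unique $c\in\R^3$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Smoothness.} Given $R>0$ and $\tau_1\in\Sp^2$, apply Lemma~\ref{lem:frame} and choose $z_i\in\Q^3$ with $|z_i-R\tau_i|<\ve R/2$. For $|p|<\ve R/2$ and $\tau_i\neq\pm\tau_j$, put $\xi_{ij}(p):=\xi((z_i-p)\times(z_j-p))$. Consider the linear system
\[
g_i\cdot(z_i-p)=0,\qquad (g_i-g_j)\cdot\xi_{ij}(p)=-g(z_j-z_i)\cdot\xi_{ij}(p)
\]
for the unknowns $g_1,\dots,g_n$. Its coefficients and right-hand side are smooth in $p$. Its matrix is injective by Lemma~\ref{lem:frame}, and so has a smooth left inverse. For rational $p$, the vectors $g_i=g(z_i-p)$ solve the system by~\eqref{eq:second}. Hence $g$ agrees with a smooth map at the rational points near $R\tau_1$. It follows that $g$ extends to a smooth, odd, $1$-homogeneous map on $\Omega$, with $g(v)\cdot v=0$, such that
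\begin{equation}\label{eq:linear}
v\mapsto g(v)\cdot\xi(\nu)\quad\text{is linear on }\nu^\perp=T_{\xi(\nu)}\partial W,\quad\text{for every }\nu .
\end{equation}

\smallskip\noindent\textbf{Step 2: $g$ is linear on $\nu^\perp$ for $\nu\in\mathcal N$.} If we regard $g(v)$ as a covector, the properties just listed are invariant under linear changes of coordinates. We may therefore use~\eqref{eq:graph} at $\xi(\nu)$. By~\eqref{eq:linear}, there is a smooth $\R^2$-valued map $k$ with
\[
g\bigl(a,-Dh(y)\cdot a\bigr)\cdot\bigl(y,1-h(y)\bigr)=k(y)\cdot a\qquad\text{for }0\neq a\in\R^2\text{ and small }y .
\]
Let $a=(\cos\theta,\sin\theta)$ and $b=(-\sin\theta,\cos\theta)$, and write $g(a,0)=(\rho\,b,\,\rho')$ with $\rho,\rho'\in\R$. The curve $\{Dh(y)\cdot a=0\}$ has a parametrization $y(s)=sb-s^2(DP(b)\cdot a)\,a+O(s^3)$. Along it, the identity reads
\[
\rho s+\rho'(1-\tfrac12s^2)+O(s^3)=k(y(s))\cdot a .
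\]
Set $K:=Dk(0)$. Comparing the coefficients of $1,s,s^2$ gives $\rho'=k(0)\cdot a$, $\rho=Kb\cdot a$, and
\[
2\,(DP(b)\cdot a)\,(Ka\cdot a)=k(0)\cdot a+D^2k(0)[b,b]\cdot a .
\]
The right-hand side is a trigonometric polynomial in $\theta$ of degree at most three. The factor $DP(b)\cdot a=-\frac{d}{d\theta}P(b)$ has degree exactly three. Therefore $Ka\cdot a$ is constant, which means that the symmetric part of $K$ is a multiple of the identity. Then $\rho=Kb\cdot a$ is constant too, and $g(a,0)=(\rho\,b,\,k(0)\cdot a)$ is linear in $a$.

\smallskip\noindent\textbf{Step 3: Conclusion.} We return to the original coordinates. The linear maps $\nu^\perp\to\R^3$ with $g(v)\perp v$ form a three-dimensional space, consisting of the maps $v\mapsto c\times v$. So $g(v)=c_\nu\times v$ on $\nu^\perp$ for each $\nu\in\mathcal N$, and $c_\nu-c_{\nu'}$ is parallel to $\nu\times\nu'$. For independent $\nu,\nu',\nu''\in\mathcal N$, the three cyclic differences sum to zero and are parallel to three independent vectors. Hence they vanish, and $c_\nu=c$ is constant.

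The map $\tilde g(v):=g(v)-c\times v$ satisfies~\eqref{eq:linear}. It vanishes on $\nu^\perp$ for all $\nu\in\mathcal N$, and so on two distinct lines in every plane through the origin. Thus $\tilde g(v)\cdot\xi(\nu)=0$ whenever $\nu\perp v$, and $\tilde g=0$ by (a).
\end{proof}

\subsection{Edge fields}

For a $C^1$ vector field $X$, formula~\eqref{eq:fv} gives
\begin{equation}\label{eq:curl}
\la B(\nu),DX\rg=\nu\cdot\curl\bigl(\xi(\nu)\times X\bigr).
\end{equation}
So the first variation of a triangle depends only on the vectors $w_X(a,b):=\int_{[a,b]}X\times dx$ attached to its sides. The next definition keeps the algebraic properties of these vectors and imposes no continuity.

\begin{definition}\label{def:edge}
An \emph{edge} is an ordered pair of distinct points $a,b\in\Q^3$ with $[a,b]\subset\Omega$. A \emph{rational triangle} is a non-degenerate closed triangle in $\Omega$ with vertices in $\Q^3$. An \emph{edge field} $w$ assigns to each edge a vector $w(a,b)\in\R^3$, so that
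\[
w(a,b)\perp b-a,\qquad w(b,a)=-w(a,b),\qquad w(a,c)=w(a,b)+w(b,c)\ \text{ if $b$ lies between $a$ and $c$}.
\]
For a triangle $\Delta=[a,b,c]$ we set
\[
dw(\Delta):=\xi\bigl((b-a)\times(c-a)\bigr)\cdot\bigl(w(a,b)+w(b,c)+w(c,a)\bigr).
\]
We write $dw\geq0$ if $dw(\Delta)\geq0$ for all rational triangles.
\end{definition}

Since $\xi$ is odd, $dw(\Delta)$ does not depend on the order of the vertices. Let $|\Delta|$ denote the multiplicity-one varifold of $\Delta$. By~\eqref{eq:curl} and Stokes' theorem,
\begin{equation}\label{eq:stokes}
[\delta_F|\Delta|](X)=dw_X(\Delta).
\end{equation}

The following estimate controls $w$ on all segments in a small ball by finitely many of its values. Its points need not be rational.

\begin{lemma}\label{lem:local}
Suppose that $F$ is not ellipsoidal, and fix $\mathcal D$ and $\ve$ as in Lemma~\ref{lem:frame}, with $\ve$ sufficiently small. Let $x_0\in\R^3$, $R>0$, and $|z_i-x_0-R\tau_i|\leq\ve R/2$, and let $a\neq b$ lie in $B_{\ve R/2}(x_0)$. Suppose that vectors $w(p,p')=-w(p',p)\perp p'-p$ are given for distinct $p,p'\in\{a,b,z_1,\dots,z_n\}$, and that $dw(\Delta)\geq0$ for all non-degenerate triangles with vertices in this set. Then
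\[
|w(a,b)|\leq C_F\max_{i\neq j}|w(z_i,z_j)| .
\]
\end{lemma}

\begin{proof}
Let $t$ be the maximum on the right. The inequalities for the triangles $[a,z_i,z_j]$ allow us to apply Lemma~\ref{lem:frame} with $v_i=(z_i-a)/R$ and $g_i=w(a,z_i)$. This gives $|w(a,z_i)|\leq Ct$. In the same way, $|w(b,z_i)|\leq Ct$.

Let $u:=(b-a)/|b-a|$ and $g:=w(a,b)$. After relabeling the axes, we may assume that $|u\cdot e_3|\geq1/\sqrt3$. The four triangles $[a,b,z_i]$ with $\tau_i\in\{\pm e_1,\pm e_2\}$ give $g\cdot\xi(u\times v_i)\geq-Ct$. Hence $|g\cdot\xi(u\times e_l)|\leq Ct+C\ve|g|$ for $l=1,2$. Since $g\perp u$, property (a) and compactness yield $|g|\leq Ct+C\ve|g|$. The last term is absorbed when $\ve$ is small.
\end{proof}

\subsection{Expanding vector fields}

\begin{definition}\label{def:expanding}
An $\R^3$-valued distribution $X$ on an open set is \emph{expanding} if $\la B(\nu),DX\rg$ is a non-negative distribution for every $\nu\in\Sp^2$.
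\end{definition}

\begin{lemma}\label{lem:BD}
Expanding distributions on $\Omega$ belong to $L^1_{\rm loc}(\Omega)$. A sequence of them that is bounded in $L^1_{\rm loc}(\Omega)$ has a subsequence converging in $L^1_{\rm loc}(\Omega)$. If $\la B(\nu),DX\rg=0$ on $\Omega$ for all $\nu$, then $X$ is affine.
\end{lemma}

\begin{proof}
The linear isometries of $F$ form a compact group, which preserves a scalar product with some matrix $H$. Suppose that $\la B(\nu),A\rg=0$ for all $\nu$. Then $L:=(\tr A)I-A^t$ satisfies $DF(\nu)\cdot L\nu=0$, so it generates isometries of $F$, and $HL$ is antisymmetric. Hence $2\tr A=\tr L=0$, and $GA$ is antisymmetric for $G:=H^{-1}$. By linear algebra, each entry of $GA+(GA)^t$, as a function of an arbitrary matrix $A$, is therefore a linear combination of finitely many functionals $\la B(\nu_i),A\rg$.

If $X$ is expanding, each $\la B(\nu_i),DX\rg$ is a Radon measure, and so is the symmetric gradient of $GX$. A distribution whose symmetric gradient is a measure is locally a function of bounded deformation, and the space $BD$ of a ball embeds compactly in $L^1$~\cite[Chapter II]{Te}. Testing with a cutoff bounds the local masses of the non-negative measures $\la B(\nu_i),DX\rg$ by local $L^1$ norms of $X$. This proves the first two claims. The third holds because a field with zero symmetric gradient on a connected open set is affine.
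\end{proof}

\begin{proposition}\label{prop:alpha}
The supremum defining $\alpha_F$ is attained in $(1,2]$, and $\alpha_F=2$ if and only if $F$ is ellipsoidal. If $q>1$ and $\beta\in(\alpha_F,2]$, then every expanding distribution on $\Omega$ with $X(q\,\cdot)=q^{1-\beta}X$ is zero.
\end{proposition}

\begin{proof}
\textbf{Step 1: The supremum is attained.} For a smooth norm $\phi$ and $X=x/\phi(x)^\alpha$, we compute
\begin{equation}\label{eq:radial}
\la B(\nu),DX\rg=\phi^{-\alpha}\Bigl[(2-\alpha)F(\nu)+\alpha\,\frac{(\nu\cdot x)\,(\xi(\nu)\cdot D\phi(x))}{\phi(x)}\Bigr].
\end{equation}
Take $\phi=F^\circ$ and normalize $F(\nu)=\phi(x)=1$. Both factors in the numerator lie in $[-1,1]$. If $|\nu\cdot x|=1$, then $x=\pm\xi(\nu)$ and their product is $1$. So the product is at least $-\kappa$ for some $\kappa\in[0,1)$, and $X$ is expanding for $\alpha=2/(1+\kappa)>1$. For ellipsoidal $F$ the product is $(\nu\cdot x)^2$, so $\alpha_F=2$.

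Now take expanding fields of degrees $1-\alpha_k$ with $\alpha_k\to\alpha_F$, normalized in $L^1(B_2\setminus B_1)$. By homogeneity they are bounded in $L^1_{\rm loc}(\Omega)$. Lemma~\ref{lem:BD} gives a non-zero expanding limit of degree $1-\alpha_F$.

\smallskip\noindent\textbf{Step 2: Fields of degree $-1$ are radial.} Suppose that $F$ is not ellipsoidal and that $X$ is expanding and homogeneous of degree $-1$. By Fubini's theorem, a sequence of mollifications of $X$ converges to $X$ in $L^1_{\rm loc}(\nu^\perp\setminus\{0\})$ for almost every $\nu$. By~\eqref{eq:curl}, the $1$-form $\omega=\xi(\nu)\cdot(X\times dx)$ satisfies $d\omega\geq0$ on such a punctured plane, oriented by $\nu$. In polar coordinates $x=r\tau(\theta)$, homogeneity gives
\[
\omega=f_1(\theta)\,\frac{dr}{r}+f_2(\theta)\,d\theta,\qquad f_1=\xi(\nu)\cdot\bigl(X(\tau)\times\tau\bigr).
\]
Hence $f_1'\leq0$ on the circle, so $f_1$ is constant. This says that $g(\tau)=X(\tau)\times\tau$ satisfies~\eqref{eq:first} almost everywhere. By Lemma~\ref{lem:first}, $X=u(x)\,x$ for a function $u$ of degree $-2$.

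\smallskip\noindent\textbf{Step 3: Radial fields vanish.} Since $x\cdot Du=-2u$, we have
\[
0\leq\la B(\nu),DX\rg=-(\nu\cdot x)\,\xi(\nu)\cdot Du .
\]
By (b), $Du$ is locally a measure. Write $Du=\zeta\,|Du|$ with $|\zeta|=1$. Using a countable dense set of normals, we see that for $|Du|$-almost every $x$,
\[
\zeta(x)\cdot\xi(\nu)\leq0\qquad\text{whenever }\nu\cdot x\geq0 .
\]
Applied to $\pm\nu\perp x$, this gives $\zeta(x)\perp\Gamma_x$. So $Du=0$ on $\mathcal O$, and then $u=0$ on $\mathcal O$. Next, (b) with $e=x/|x|$ and $y=e+c_0\zeta(x)$ gives $\zeta(x)\cdot x\leq-c_0|x|$. Therefore
\[
c_0|x|\,|Du|\leq-x\cdot Du=2u .
\]
It follows that $u\geq0$, that $u\in W^{1,1}_{\rm loc}(\Omega)$, and that $\log(u+s)$ is locally Lipschitz on $\Omega$, uniformly in $s>0$. This function equals $\log s$ on $\mathcal O$, so letting $s\downarrow0$ gives $u=0$. Together with Step 1, this proves $\alpha_F<2$.

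\smallskip\noindent\textbf{Step 4: Discrete homogeneity.} Let $X$ be as in the last assertion. The field $\bar X(x):=\int_1^qs^{\beta-2}X(sx)\,ds$ is expanding and homogeneous of degree $1-\beta$, so it is zero. Each field $X(s\,\cdot)$ is expanding, and they depend continuously on $s$ as distributions. Hence $\la B(\nu),DX\rg=0$ for all $\nu$. By Lemma~\ref{lem:BD}, $X$ is affine. Since $q^{1-\beta}<1$, it vanishes.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first turn edge fields into vector fields. Fix an integer $q\geq2$ and a number $\lambda>0$. Let $\mathcal W_\lambda$ be the vector space of edge fields that satisfy
\[
w(qa,qb)=\lambda\,w(a,b).
\]

\begin{proposition}\label{prop:average}
Suppose that $F$ is not ellipsoidal, and let $w\in\mathcal W_\lambda$ be non-zero with $dw\geq0$. Then there is a non-zero expanding distribution $X$ on $\Omega$ with $X(q\,\cdot)=\lambda q^{-1}X$.
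\end{proposition}

\begin{proof}
\textbf{Step 1: Averaging.} Apply Lemma~\ref{lem:local} with $B_{2R}(x_0)\subset\Omega$ and rational $z_i$. It shows that $w$ is bounded on the edges near any $x_0\in\Omega$. By subdivision, $w$ is bounded on the edges contained in any compact subset of $\Omega$.

Since $w$ has no known regularity, we average it with an invariant integral in the sense of Banach~\cite{Ba}. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For a bounded function $f$ on $\Q^3$ with bounded support, set
\[
M[f]:=\lim_{l\to\mathcal U}\frac1l\sum_{k=1}^l h_{l,k}^3\sum_{y\in h_{l,k}\Z^3}f(y),\qquad h_{l,k}:=\frac1{l!\,q^k}.
\]
This functional is linear and positive, and it equals the integral on $C_c(\R^3)$. It is invariant under rational translations, because a rational vector lies in all the lattices once $l$ is large. Shifting $k$ by one shows that $M[f(q\,\cdot)]=q^{-3}M[f]$.

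For $\varphi\in C_c^\infty(\Omega)$ write $\varphi_u:=\varphi(\cdot-u)$. If $0\neq v\in\Q^3$ and $[y,y+v]\subset\Omega$ for all $y\in\spt\varphi$, define
\[
T_v(\varphi):=M\bigl[\,y\mapsto\varphi(y)\,w(y,y+v)\,\bigr]\in v^\perp .
\]
In the estimates below, $\varphi$ is supported in a given compact set and $|v|\leq r_0$. The constants $r_0$ and $C$ may depend on that set and on $w$. To begin with, $|T_v(\varphi)|\leq C\|\varphi\|_{C^0}$.

\smallskip\noindent\textbf{Step 2: Short edges.} If $u$ and $v$ point in the same direction, additivity gives $T_{u+v}(\varphi)=T_u(\varphi)+T_v(\varphi_u)$. Exchanging $u$ and $v$, we get $T_v(\varphi_u-\varphi)=T_u(\varphi_v-\varphi)$. So for every positive integer $l$,
\begin{equation}\label{eq:cocycle}
T_v(\varphi)-l\,T_{v/l}(\varphi)=\sum_{k=1}^{l-1}T_{v/l}(\varphi_{kv/l}-\varphi)=\sum_{k=1}^{l-1}T_{kv/l}(\varphi_{v/l}-\varphi).
\end{equation}
The last sum is at most $C|v|\|\varphi\|_{C^1}$ in norm. Taking $v=lu$ with $l=\lfloor r_0/|u|\rfloor$ yields
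\begin{equation}\label{eq:short}
|T_u(\varphi)|\leq C|u|\,\|\varphi\|_{C^1}.
\end{equation}
We insert~\eqref{eq:short}, for a slightly larger compact set, in the last sum of~\eqref{eq:cocycle}. This gives $|T_v(\varphi)-lT_{v/l}(\varphi)|\leq C|v|^2\|\varphi\|_{C^2}$. For any fixed rational $v\neq0$, comparing the indices $l$ and $l'$ with $ll'$ now shows that $lT_{v/l}(\varphi)$ is a Cauchy sequence. Its limit $g_\varphi(v)\in v^\perp$ is homogeneous under positive rational factors, and
\begin{equation}\label{eq:taylor}
|T_v(\varphi)-g_\varphi(v)|\leq C|v|^2\|\varphi\|_{C^2}\qquad\text{for small }v .
\end{equation}
The identity $T_{-v}(\varphi)=-T_v(\varphi_{-v})$ and~\eqref{eq:short} show that $g_\varphi$ is odd.

\smallskip\noindent\textbf{Step 3: The vector field.} Let $\varphi\geq0$ and $u\times v\neq0$. Averaging the inequality $dw\geq0$ over the triangles $[y,\,y+u/l,\,y+(u+v)/l]$ gives
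\[
\xi(u\times v)\cdot\bigl(T_{u/l}(\varphi)+T_{v/l}(\varphi_{u/l})-T_{(u+v)/l}(\varphi)\bigr)\geq0 .
\]
Multiply by $l$ and let $l\to\infty$. By~\eqref{eq:short}, we obtain $\xi(u\times v)\cdot(g_\varphi(u)+g_\varphi(v)-g_\varphi(u+v))\geq0$. Replacing $(u,v)$ by $(-u,-v)$ reverses the sign of this expression. So $g_\varphi$ satisfies~\eqref{eq:second}, and by linearity this holds for every test function $\varphi$. Lemma~\ref{lem:second} gives a vector $X(\varphi)$ with $g_\varphi(v)=X(\varphi)\times v$. It is linear in $\varphi$, and~\eqref{eq:short} shows that $X$ is a distribution on $\Omega$. The scaling laws of $w$ and $M$ give $T_{qv}(\varphi(\cdot/q))=q^3\lambda T_v(\varphi)$, which means that $X(q\,\cdot)=\lambda q^{-1}X$.

Whenever $T_v(\varphi)$ is defined, it equals $\sum_{k=0}^{l-1}T_{v/l}(\varphi_{kv/l})$. By~\eqref{eq:taylor}, letting $l\to\infty$ gives
\begin{equation}\label{eq:represent}
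T_v(\varphi)=\int_0^1X(\varphi_{tv})\times v\,dt .
\end{equation}
Fix $\varphi\geq0$. The field $Y(x):=X(\varphi_x)$ is smooth near $0$, and $DY(0)=(DX)(\varphi)$. For rational $a,b$ near $0$, formula~\eqref{eq:represent} says that $M[\varphi(y)w(y+a,y+b)]=w_Y(a,b)$. Therefore $dw_Y(\Delta)=M[\varphi(y)\,dw(\Delta+y)]\geq0$ for all triangles $\Delta$ near $0$ with rational vertices. Shrinking $\Delta$ to $0$ in~\eqref{eq:stokes} gives $\la B(\nu),DY(0)\rg\geq0$ for a dense set of $\nu$, and hence for all $\nu$. Thus $X$ is expanding.

\smallskip\noindent\textbf{Step 4: $X$ is not zero.} Suppose that $X=0$. Then every $T_v$ vanishes, by~\eqref{eq:represent}. Take rational points $a,b,z_i$ as in Lemma~\ref{lem:local}, with $B_{2R}(x_0)\subset\Omega$. We translate the $z_i$ while keeping $a$ and $b$ fixed. That is, we put $a^y:=a$, $b^y:=b$, $z_i^y:=z_i+y$, and
\[
w_r(p,p'):=M\bigl[\eta_r(y)\,w(p^y,p'^{\,y})\bigr],\qquad p\neq p'\in\{a,b,z_1,\dots,z_n\}.
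\]
These vectors are bounded as $r\downarrow0$. Moreover, $w_r(a,b)=w(a,b)$ and $w_r(z_i,z_j)=0$. Because $w$ is locally bounded and $\xi$ is continuous, any subsequential limit of $w_r$ satisfies the orthogonality relations and the inequalities in Lemma~\ref{lem:local}. That lemma gives $w(a,b)=0$. Since $x_0$ is arbitrary, subdivision gives $w=0$, a contradiction.
\end{proof}

We can now find triangles in equilibrium.

\begin{proposition}\label{prop:duality}
Let $\beta\in(\alpha_F,2]$, let $q\geq2$ be an integer, and set $\lambda:=q^{2-\beta}$. For every rational triangle $\Delta_0$, there are rational triangles $\Delta_1,\dots,\Delta_k$ and numbers $\theta_0,\dots,\theta_k>0$ such that
\begin{equation}\label{eq:balance}
\sum_{i=0}^k\theta_i\,dw(\Delta_i)=0\qquad\text{for every }w\in\mathcal W_\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Since $\alpha_F<2$, the norm $F$ is not ellipsoidal. Enumerate the rational triangles, and suppose that the claim fails. Then $w\mapsto-dw(\Delta_0)$ is not a finite non-negative combination of the functionals $w\mapsto dw(\Delta)$ on $\mathcal W_\lambda$. For each $l$, Farkas' lemma gives $w_l\in\mathcal W_\lambda$ with $dw_l(\Delta_0)>0$ and $dw_l\geq0$ on the first $l$ triangles.

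Cover $\{1\leq|x|\leq q\}$ by finitely many balls $B_{\ve R/2}(x_0)$ as in Lemma~\ref{lem:local}, with $B_{2R}(x_0)\subset\Omega$ and rational $z_i$. Let $[w]$ be the maximum of $|w(z_i,z_j)|$ over all these configurations. The dilates of the balls by powers of $q$ cover $\Omega$, so each edge splits into finitely many edges that lie in such dilates. For each piece, Lemma~\ref{lem:local} involves only finitely many triangles. Hence, for each edge $(a,b)$,
\[
|w_l(a,b)|\leq C(a,b)\,[w_l]\qquad\text{for all sufficiently large }l .
\]
Applied to the sides of $\Delta_0$, this shows that $[w_l]>0$ for large $l$. Normalize so that $[w_l]=1$. There are countably many edges, so a subsequence converges on every edge. The limit $w\in\mathcal W_\lambda$ has $[w]=1$ and $dw\geq0$. Proposition~\ref{prop:average} gives a non-zero expanding $X$ with $X(q\,\cdot)=q^{1-\beta}X$. This contradicts Proposition~\ref{prop:alpha}.
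\end{proof}

For the upper bound we need two properties of the extremal field.

\begin{lemma}\label{lem:extremal}
Suppose that $F$ is not ellipsoidal. Let $X\neq0$ be expanding on $\Omega$ and homogeneous of degree $1-\alpha$, where $1<\alpha<2$. Then $X_r:=X*\eta_r$ is expanding on $\R^3$, and for small $r$,
\[
|X_r|\leq C\log(1/r)\ \text{ on }\bar B_1\setminus B_{1/2},\qquad \la B(\nu),DX_r\rg\geq c\,r^{-\alpha}\ \text{ on }B_{r/2}\text{ for all }\nu\in\Sp^2 .
\]
\end{lemma}

\begin{proof}
We have $\int_{B_s}|X|=Cs^{4-\alpha}=o(s)$ as $s\downarrow0$. A cutoff at the origin shows that $X$ is expanding on $\R^3$, and hence so is $X_r$.

\smallskip\noindent\textbf{Step 1: Line integrals.} Let $\frac14\leq|x_0|\leq2$ and $U:=B_{\ve/2}(x_0)$. By~\eqref{eq:stokes}, Lemma~\ref{lem:local} applies to $w_{X_s}$ with $z_i=x_0+\tau_i+y$. Integrating over $|y|<\ve/2$ gives
\[
|w_{X_s}(a,b)|\leq C\|X_s\|_{L^1(B_4)}\leq C\qquad\text{for }a,b\in U\text{ and }0<s<1 .
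\]
Along a sequence $s\downarrow0$, we have $X_s\to X$ in $L^1_{\rm loc}$ on almost every open ray from the origin. Using radial segments and homogeneity, we find that $X\times x$ is locally bounded in $\Omega$. Integrating by parts along lines parallel to a unit vector $e$, we also get $|\int\psi\,X_s\times e|\leq C\int|\partial_e\psi|$ for $\psi\in C^\infty_c(U)$. Hence
\begin{equation}\label{eq:dual}
\Bigl|\int\psi X\Bigr|\leq C\|D\psi\|_{L^1}\qquad\text{for }\psi\in C_c^\infty(U).
\end{equation}

\smallskip\noindent\textbf{Step 2: The logarithmic bound.} Let $\psi(x):=\eta_r(x_0-x)$ and $A:=DX_r(x_0)=-\int X\otimes D\psi$. Homogeneity gives $-\int(x\cdot D\psi)X=(4-\alpha)\int\psi X$. Therefore
\begin{align*}
(Ae_j)\times x_0&=-\int\partial_j\psi\;X\times x-\int\partial_j\psi\;X\times(x_0-x),\\
Ax_0&=(4-\alpha)\int\psi X-\int\bigl((x_0-x)\cdot D\psi\bigr)X .
\end{align*}
The first integral is $O(1/r)$ because $X\times x$ is bounded near $x_0$. The other three are $O(1/r)$ by~\eqref{eq:dual}. So $A=e\otimes\zeta+O(1/r)$, where $e=x_0/|x_0|$ and $\zeta\perp e$. The inequality $\la B(\nu),A\rg\geq0$ becomes $(\nu\cdot e)(\zeta\cdot\xi(\nu))\leq C/r$. If $\zeta\neq0$, choosing $\nu$ by (b) with $y=e+c_0\zeta/|\zeta|$ gives $|\zeta|\leq C/r$.

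We have shown that $|DX_r|\leq C/r$ on $\bar B_2\setminus B_{1/4}$. On $\bar B_1\setminus B_{1/2}$, both $X_r$ and $X_{2r}$ are therefore within $C$ of $X_r*\eta_{2r}=X_{2r}*\eta_r$. Summing over dyadic scales proves the first estimate.

\smallskip\noindent\textbf{Step 3: Strict positivity.} Let $Y:=X_1$. Since $X_r(x)=r^{1-\alpha}Y(x/r)$, Step 2 gives $|Y(x)|\leq C|x|^{1-\alpha}\log|x|$ for large $|x|$. So $Y$ tends to zero at infinity.

Suppose that $\la B(\nu_0),DX\rg=0$ for some $\nu_0$. Then, at every point, $\nu\mapsto\la B(\nu),DY\rg$ has a minimum at $\nu_0$. With $\xi_0:=\xi(\nu_0)$ and $f:=\nu_0\cdot Y$, differentiating in $\nu$ gives
\begin{equation}\label{eq:critical}
(\dv Y)\,\xi_0-\partial_{\xi_0}Y=D^2F(\nu_0)\,Df .
\end{equation}
The left-hand side is divergence-free, so $\tr(D^2F(\nu_0)D^2f)=0$. This equation is elliptic on each plane parallel to $\nu_0^\perp$, and the maximum principle gives $f=0$. The scalar product of~\eqref{eq:critical} with $\nu_0$ now gives $\dv Y=0$. Then $\partial_{\xi_0}Y=0$, and so $Y=0$. By scaling, $X_r=0$ for all $r$, which contradicts $X\neq0$.

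Each measure $\la B(\nu),DX\rg$ is thus non-zero, and by homogeneity it charges $B_{1/2}$. So $\la B(\nu),DY(x)\rg>0$ on the compact set $\{|x|\leq\frac12,\ |\nu|=1\}$. The second estimate follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
The assertions on $\alpha_F$ are in Proposition~\ref{prop:alpha}.

\smallskip\noindent\textbf{Step 1: The upper bound.} For ellipsoidal $F$, part $(i)$ follows from the monotonicity formula after a linear change of variables. Otherwise, apply Lemma~\ref{lem:extremal} with $\alpha=\alpha_F$. Choose $\chi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$. Testing stationarity with $\chi X_r$ gives, for small $r$,
\[
c\,r^{-\alpha_F}\|V\|(B_{r/2})\leq\int\chi\,\la B(\nu),DX_r\rg\,dV=-\int\la B(\nu),X_r\otimes D\chi\rg\,dV\leq C\log(1/r)\,\|V\|(B_1).
\]
For the remaining radii, $(i)$ is trivial.

\smallskip\noindent\textbf{Step 2: The examples.} Let $\beta\in(\alpha_F,2]$, fix an integer $q\geq2$, and set $\lambda:=q^{2-\beta}\geq1$. With $\Delta_i$ and $\theta_i$ from Proposition~\ref{prop:duality}, define
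\begin{equation}\label{eq:V}
V:=\sum_{j\in\Z}\sum_{i=0}^k\lambda^j\theta_i\,|q^{-j}\Delta_i| .
\end{equation}
The sum is locally finite in $\Omega$, and its $j$-th term has mass $Cq^{-\beta j}$. Hence $0<\|V\|(B_r)<\infty$ and $\|V\|(B_{r/q})=q^{-\beta}\|V\|(B_r)$ for all $r>0$. This proves the mass bounds.

Let $X\in C_c^1(\Omega;\R^3)$. On each edge, the sum
\[
w(a,b):=\sum_{j\in\Z}\lambda^j\,w_X(q^{-j}a,q^{-j}b)
\]
has finitely many non-zero terms, and it defines an element of $\mathcal W_\lambda$. By~\eqref{eq:stokes} and~\eqref{eq:balance},
\[
[\delta_FV](X)=\sum_i\theta_i\,dw(\Delta_i)=0 .
\]
For $X\in C_c^1(\R^3;\R^3)$, it follows that $[\delta_FV](X)=[\delta_FV](\chi(\cdot/r)X)=O(r^{\beta-1})$. Since $\beta>1$, letting $r\downarrow0$ shows that $V$ is $F$-stationary in $\R^3$.

Finally, multiply the weights by a constant so that $\theta_i\geq1$. Dilate the whole configuration so that no $\Delta_i$ meets $B_1$. Then only terms with $j>0$ meet $B_1$, so the multiplicity there is at least one.
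\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The monotonicity formula and a linear change of variables show that $(i)$ implies $(ii)$. Translation and scaling show that $(ii)$ implies $(iii)$. It remains to prove the last assertion, since~\eqref{eq:blowup} contradicts $(iii)$.

If $F$ is not ellipsoidal, the parallelogram law fails for some pair of vectors. Hence the restriction $F'$ of $F$ to some three-dimensional subspace $E$ is a non-ellipsoidal elliptic norm. Let $V'$ be the varifold in $E$ given by Theorem~\ref{thm:exponent}$(ii)$ for some $\beta\in(\alpha_{F'},2)$. Set $Z:=E^\perp$ and $V:=V'\times Z$.

The normals of $V$ lie in $E$. For $\nu\in E$, the projection of $DF(\nu)$ to $E$ is $DF'(\nu)$. In~\eqref{eq:fv}, every term with a derivative along $Z$ integrates to zero. What remains is the integral over $z\in Z$ of $\delta_{F'}V'$ applied to the $E$-component of $X(\cdot+z)$, and this vanishes. So $V$ is $F$-stationary. In $B_1$ it has finite mass and multiplicity at least one. For $x\in Z$,
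\[
\|V\|(B_r(x))\geq c\,r^{m-2}\|V'\|(B_{r/2})\geq c\,r^{m-(2-\beta)} .\qedhere
\]
\end{proof}

\begin{remark}
We add two observations on Theorem~\ref{thm:exponent}.
\begin{enumerate}[(i)]
\item The loss in the exponent is at most quadratic in the distance from the area. Suppose that $\sigma:=\sup_{\Sp^2}|DF(\nu)-\nu|\leq\frac12$. For unit vectors $x$ and $\nu$ we have $(\nu\cdot x)(\xi(\nu)\cdot x)\geq-\sigma^2/4$ and $F(\nu)\geq\frac12$. Then~\eqref{eq:radial} with $\phi=|\cdot|$ gives $\alpha_F\geq2-\sigma^2$.
\item For every non-ellipsoidal $F$, the case $\beta=2$ gives a stationary varifold whose mass ratios at $0$ are bounded but have no limit. Choose $\Delta_0$ so that its interior contains the point of its plane closest to the origin. For any triangle $\Delta\subset\Omega$, the derivative of $r\mapsto\mathcal H^2(\Delta\cap B_r)$ is continuous except for at most one upward jump. For $\Delta_0$ this jump does occur. So $r^{-2}\|V\|(B_r)$ is periodic in $\log r$ and not constant. The blow-ups of $V$ at $0$ are its dilates, and none of them is a cone.
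\end{enumerate}
\end{remark}

\section{Examples with integer multiplicity}\label{sec:integral}

We now prove Theorem~\ref{thm:integral}.

\subsection{Arithmetic norms}

Call an elliptic norm on $\R^3$ \emph{arithmetic} if $DF(\nu)\in\Q^3$ for all $\nu\in\Q^3\setminus\{0\}$.

\begin{lemma}\label{lem:arithmetic}
Let $F$ be arithmetic, and let $q\geq2$ and $\lambda\geq1$ be integers with $\beta:=2-\log\lambda/\log q>\alpha_F$. Then the varifold in Theorem~\ref{thm:exponent}$(ii)$ can be chosen integral in $B_1$.
\end{lemma}

\begin{proof}
The space $\mathcal W_\lambda$ is defined by linear equations with rational coefficients in the components of the vectors $w(a,b)$. Each equation involves finitely many unknowns. By algebraic duality, a linear form in finitely many unknowns vanishes on $\mathcal W_\lambda$ exactly when it is a finite linear combination of these equations. Write the form in~\eqref{eq:balance} as such a combination.

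Since $F$ is arithmetic, each form $w\mapsto dw(\Delta_i)$ has rational coefficients. So the $\theta_i$ and the coefficients of the combination solve a finite homogeneous linear system over $\Q$. Its rational solutions are dense in its real solutions. We may therefore take all $\theta_i$ positive and rational, and then integral after clearing denominators. The weights $\lambda^j\theta_i$ with $j>0$ in~\eqref{eq:V} are then integers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}$(i)$]
Let $E:=\R^3\times\{0\}\subset\R^{m+1}$. The elliptic norms with non-ellipsoidal restriction to $E$ form an open dense set. We show that each such $F$ can be approximated by norms whose restriction is also arithmetic.

Enumerate the rational lines of $E$ through the origin as $\R\nu_1,\R\nu_2,\dots$. Choose smooth, odd, $0$-homogeneous functions $\chi_k$ on $\R^{m+1}\setminus\{0\}$ with $\chi_k=1$ near $\nu_k$ and $\chi_k=0$ near $\nu_1,\dots,\nu_{k-1}$. Set
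\[
\tilde F(\nu):=F(\nu)+\sum_{k\geq1}\chi_k(\nu)\,(c_k\cdot\nu),\qquad c_k\in\R^{m+1}.
\]
The $k$-th term is even and $1$-homogeneous. It changes the gradient at $\nu_k$ by $c_k$, and it does not change the gradients at $\nu_1,\dots,\nu_{k-1}$. Given $l$, choose the $c_k$ inductively so that the gradient at $\nu_k$ becomes rational and the $k$-th term has $C^{k+l}(\Sp^m)$ norm at most $2^{-k-l}$. As $l\to\infty$, the functions $\tilde F$ converge smoothly to $F$ on $\Sp^m$. So for large $l$, $\tilde F$ is an elliptic norm, and $\tilde F|_E$ is arithmetic and not ellipsoidal.

Apply Lemma~\ref{lem:arithmetic} to $\tilde F|_E$ with $\lambda=2$ and $q$ large. The product of the resulting varifold with $E^\perp$ is integral in $B_1$. As in the proof of Theorem~\ref{thm:main}, it is $\tilde F$-stationary and satisfies~\eqref{eq:blowup}.
\end{proof}

\subsection{Higher codimension}

Let $\mathcal R$ be the orthogonal reflection of $\R^N$ whose fixed space is $\R^{m+1}\times\{0\}$.

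\begin{lemma}\label{lem:reflect}
Let $\Psi\in C^1(\G(N,m))$ be invariant under $\mathcal R$, and suppose that $\Psi(\nu^\perp\cap\R^{m+1})=F(\nu)$ for all unit vectors $\nu\in\R^{m+1}$. Then every $F$-stationary varifold in $\R^{m+1}$ is $\Psi$-stationary in $\R^N$.
\end{lemma}

\begin{proof}
Both $V$ and $\Psi$ are invariant under $\mathcal R$. So $\delta_\Psi V$ takes the same value on $X$ and on $\tilde X:=\frac12(X+\mathcal R\,X\circ\mathcal R)$. The flow of $\tilde X$ preserves $\R^{m+1}$, where the two energies agree. Hence $[\delta_\Psi V](\tilde X)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}$(ii)$]
For $T\in\G(N,m)$, project a unit $m$-vector spanning $T$ to $\bigwedge^m\R^{m+1}$. Let $n_T\in\R^{m+1}$ be the Hodge dual of this projection, defined up to sign. Fix a smooth function $\vartheta$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For a norm $F$ constructed in part $(i)$, set
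\[
\Psi(T):=1+\vartheta(|n_T|)\bigl(F(n_T)-|n_T|\bigr).
\]
This integrand is smooth and satisfies the hypotheses of Lemma~\ref{lem:reflect}. It tends to $1$ in $C^\infty$ as $F$ tends to the Euclidean norm. The varifold from part $(i)$ is therefore the required example.
\end{proof}

\begin{remark}
Lemma~\ref{lem:reflect} also applies to the explicit USAC integrands $\Psi_{h_a}(T)=h_a(|Te|,|T^\perp e|)$ of~\cite{DFT}. Here $e\in\R^{m+1}$ is a unit vector, $a>1$, and
\[
h_a(x,y)=\tfrac1{a+1}\bigl(\sqrt{a^2x^2+y^2}+\sqrt{x^2+a^2y^2}\bigr).
\]
The corresponding norm $F$ is a sum of two ellipsoidal norms, so it is elliptic. It is not ellipsoidal, because $h_a(1,0)=h_a(0,1)=1$ and $h_a(1,\pm1)^2>2$. Hence, for all $2\leq m<N$, each $\Psi_{h_a}$ has a stationary rectifiable varifold in $B_1$, with finite mass and real multiplicity at least one, that satisfies~\eqref{eq:blowup}.
\end{remark}

\end{document}
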